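\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Ch}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

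\title{Fusion of solitons for the nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two equal, in-phase solitons of the nonlinear Klein-Gordon equation fuse when they collide head-on at low speed in dimension two or three. After the collision a bounded region keeps, for all time, more charge than either soliton had, and a fixed amount of energy escapes to infinity. The result holds for a class of analytic potentials. For the standard sextic potential it applies to all ground states of large charge. No closeness to an integrable equation and no Fermi golden rule is assumed.
\end{abstract}

\section{Introduction}

This paper is about what happens when two solitons meet. We consider
\begin{equation}\tag{NKG}\label{eq}
\psi_{tt}-\Delta\psi+W'(\psi)=0,\qquad \psi:\R\times\R^N\to\C,\quad N\in\{2,3\},
\end{equation}
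where $W$ depends only on $|\psi|$. Its solitons, called \emph{Q-balls} after Coleman \cite{Col}, are orbitally stable standing waves $Q(x)e^{-i\omega t}$ and their Lorentz transforms. Their stability theory begins with \cite{Sha,GSS}. Bellazzini, Benci, Bonanno and Micheletti \cite{BBBM} obtained them from conditions on $W$ alone, as minimizers of the energy at fixed charge, by studying the ratio energy/charge.

This ratio decreases as the charge grows, so it is energetically favourable for two solitons to merge. In simulations, equal in-phase Q-balls do merge at low speed, while at high speed they separate again \cite{BS,AKPF}. The conservation laws cannot explain this. The incoming pair has enough energy to return to infinity, and in an integrable model on the line it does return \cite{BFS}. The usual explanation of soliton capture is a loss of energy by radiation \cite{KM}. For Q-balls this loss takes place while the solution is far from every known solution.

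The rigorous results on collisions concern other regimes. Multi-solitons for \eqref{eq} with a power nonlinearity were constructed in \cite{BGL}, in one time direction. Fast solitons of the Schr\"odinger equation pass through each other \cite{AFS}. Slow solitons which repel each other stay far apart, and their collision can be described precisely \cite{MM1,Mou}. Martel and Merle proved inelasticity for the quartic KdV equation \cite{MM1} and for the critical wave equation \cite{MM2}. Closest to our problem are the works on attracting pairs with zero speed at infinity. These were constructed for the Schr\"odinger equation by Nguyen \cite{Ngu} and classified for kinks by Jendrej, Kowalczyk and Lawrie \cite{JKL}, before the collision. Jendrej and Lawrie \cite{JL} proved that the analogous pair of wave map bubbles is destroyed by its collision. We know of no published proof that two stable solitons of a conservative field equation fuse.

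Our aim is to give such a proof. We make the following hypotheses on the potential:
\begin{gather}
\begin{gathered}
W(0)=0,\quad W'(\psi)=\psi-f(\psi),\quad f(\psi)=g(|\psi|^2)\psi,\\
g \text{ is real analytic on }[0,\infty),\quad g(0)=0;
\end{gathered}\tag{$H_0$}\label{H0}\\
0<\alpha_0:=\inf_{\psi\ne0}\frac{W(\psi)}{\frac12|\psi|^2}<\frac89;\tag{$H_1$}\label{H1}\\
|f''(\psi)|\lesssim|\psi|+|\psi|^r\text{ with }1\le r<3,\quad\text{or $W$ is given by \eqref{sextic}}.\tag{$H_2$}\label{H2}
\end{gather}
The model case is the sextic potential
\begin{equation}\label{sextic}
W(\psi)=\frac12|\psi|^2-\frac a4|\psi|^4+\frac b6|\psi|^6,\qquad a,b>0,
\end{equation}
for which $\alpha_0=1-3a^2/(16b)$. The simulations in \cite{BS} use it with $\alpha_0=1/2$.

Let $m(C)$ be the least energy of a state of charge $C$. Given a ground state, that is, a standing wave with this energy, let $\bB_v(L)$ be the Cauchy datum formed by two in-phase copies of it, centred at $\pm Le_1$ and moving towards each other with speed $v$. A function of $x=(x_1,x')$ is \emph{symmetric} if it depends only on $|x_1|$ and $|x'|$. The precise definitions are in Section \ref{main}. We prove the following.

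\begin{theorem}\label{thm-main}
Assume \eqref{H0}--\eqref{H2}. Let $Qe^{-i\omega t}$ be a nondegenerate ground state of charge $C$, with $m(C)<C$ and $\omega^2<8/9$. There are $C'>C$ and $v_0,K,r_0,c>0$ with the following property. If $0<v<v_0$, $L\ge1/v$, and $\psi$ is a symmetric solution of \eqref{eq} with
\begin{equation}\label{data}
\|(\psi,\psi_t)(0)-\bB_v(L)\|_{H^1\times L^2}\le L^{-K},
\end{equation}
then:
\begin{itemize}
\item[(i)] at every sufficiently large time, some ball $\{|x|<r\}$ with $r\le r_0$ contains charge at least $C'$, and the energy outside this ball is less than $m(C)$;
\item[(ii)] at every sufficiently large time $t$, the region $\{|x|>ct\}$ contains energy at least $c$.
\end{itemize}
The same conclusions hold for all even data in an $H^1\times L^2$ neighbourhood of $(\psi,\psi_t)(0)$.
\end{theorem}

Thus more than half of the total charge stays together forever, and what leaves has too little energy to form even one of the original solitons. The constants do not depend on $v$ and $L$.

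\begin{cor}\label{cor-sextic}
Let $W$ be the potential \eqref{sextic} with $0<\alpha_0<8/9$. For every sufficiently large $C$, ground states of charge $C$ exist and satisfy the hypotheses of Theorem \ref{thm-main}.
\end{cor}

\begin{rem}
Some comments on the hypotheses are in order. The inequality $m(C)<C$ is the energy/charge condition of \cite{BBBM}. Nondegeneracy is the only spectral assumption: internal modes, resonances and embedded eigenvalues are allowed. The condition $\omega^2<8/9$ holds whenever $m(C)/C\le\sqrt8/3\approx0.94$. It is needed only in Section \ref{s-rad}, and we do not know whether it can be removed. The assumption $N\ge2$ enters in the same section. The theorem does not describe the motion inside the ball, and we do not claim that the fused state converges to a standing wave.
\end{rem}

\section{Statement of the main results}\label{main}

\subsection{The equation as a dynamical system}

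The phase space is $X=H^1(\R^N,\C)\times L^2(\R^N,\C)$, with elements $\Psi=(\psi,\psi_t)$. The densities of energy, momentum and charge are
\[
e=\tfrac12|\psi_t|^2+\tfrac12|\nabla\psi|^2+W(\psi),\qquad p=-\re(\bar\psi_t\nabla\psi),\qquad -\im(\psi_t\bar\psi).
\]
The total energy and charge are $\E$ and $\Ch$. Our sign for the charge is opposite to that of \cite{BBBM}. We have $|p|\le e$ and $|\psi|^2\lesssim e$.

We use the standard Cauchy theory. Each datum in $X$ has a unique global solution in $C(\R,X)$ with $\psi\in L^3_{loc}L^6\cap L^5_{loc}L^{10}$. It depends continuously on the datum, satisfies the local conservation laws, and propagates with speed at most one. See \cite{GV} for subcritical growth. For $N=3$, \eqref{sextic} gives a lower order perturbation of the defocusing critical equation; see \cite{Kap,SS,Nak}. Both norms above are global Strichartz norms for the Klein-Gordon equation. Hence small data theory and finite speed of propagation give, for unit vectors $\theta$,
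\begin{equation}\label{small}
\int_t^\infty\|f(\psi(s))\|_{L^2(\theta\cdot x>\rho+s-t)}\,ds\lesssim\|\Psi(t)\|_{X(\theta\cdot x>\rho)}^3
\end{equation}
whenever the right side is small.

We identify $\C$ with $\R^2$, write $J$ for multiplication by $i$, and set $\ps{u,w}=\int u\cdot w\,dx$. Put $\kappa=\sqrt{1-\omega^2}$ and $F(\psi)=\frac12|\psi|^2-W(\psi)$. For $\psi=e^{-i\omega t}\Phi$ the equation becomes
\begin{equation}\label{rot}
\cF(\Phi):=\Phi_{tt}-2\omega J\Phi_t-\Delta\Phi+\kappa^2\Phi-f(\Phi)=0 .
\end{equation}
With $S(\Phi)=\int\frac12|\nabla\Phi|^2+\frac12\kappa^2|\Phi|^2-F(\Phi)$ we have
\[
H:=\E-\omega\Ch=\tfrac12\ps{\Phi_t,\Phi_t}+S(\Phi),\qquad \Ch=\omega\ps{\Phi,\Phi}-\ps{\Phi_t,J\Phi}.
\]
The vector $V=e^{i\omega t}\Psi=(\Phi,\Phi_t-\omega J\Phi)$ solves
\begin{equation}\label{ham}
V_t=\cX(V):=(V_2,\ \Delta V_1-V_1+f(V_1))+\omega JV .
\end{equation}
This system is Hamiltonian: $DH(V)w=\Omega(w,\cX(V))$, where $\Omega(u,w)=\ps{u_2,w_1}-\ps{u_1,w_2}$.

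\subsection{Ground states and pairs of solitons}

Let $m(q)=\inf\{\E(\Psi):\Ch(\Psi)=q\}$. As in \cite[Section 3.1]{BBBM}, if $\tilde\omega=\Ch(\Psi)/\|\psi\|_2^2$ then
\begin{equation}\label{polar}
\E(\Psi)=\E(|\psi|,-i\tilde\omega|\psi|)+\tfrac12\|\psi_t+i\tilde\omega\psi\|_2^2+\tfrac12\int\big(|\nabla\psi|^2-|\nabla|\psi||^2\big).
\end{equation}

\begin{definition}
A \emph{ground state} of charge $C>0$ is a standing wave $Qe^{-i\omega t}$, with $Q$ positive and radial, of charge $C$ and energy $m(C)$. It is \emph{nondegenerate} if
\begin{equation}\label{nd}
\ps{(-\Delta+\kappa^2-f'(Q))u,u}+4\omega^2\frac{\ps{Q,u}^2}{\ps{Q,Q}}\gtrsim\|u\|_{H^1}^2
\end{equation}
for all $u$ orthogonal to $JQ,\partial_1Q,\dots,\partial_NQ$.
\end{definition}

The left side of \eqref{nd} is the Hessian of the energy at fixed charge, $u\mapsto\int(\frac12|\nabla u|^2+W(u))+C^2/(2\|u\|_2^2)$. From now on $Q$ is as in Theorem \ref{thm-main}. Since $\omega^2<8/9$, we can fix
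\[
\mu\in(1/3,\kappa).
\]
The radial equation and the formula $Q=(-\Delta+\kappa^2)^{-1}f(Q)$ give
\begin{equation}\label{tail}
Q(r)\sim c_Q\,r^{-\frac{N-1}2}e^{-\kappa r},\quad c_Q>0,\qquad b_0:=\int f(Q)e^{\kappa x_1}dx>0 .
\end{equation}

Put $x^\pm=(\pm x_1-z,x')$, $Q_\pm=Q(x^\pm)$, and
\[
R=Q_++Q_-,\quad Z=\partial_zR,\quad Y=\omega\sum_\pm x_1^\pm Q_\pm,\quad \cL=-\Delta+\kappa^2-f'(R).
\]
We add an index $z$ when needed. Up to interaction terms, of size $e^{-2\kappa z}$ times a power of $z$,
\begin{equation}\label{ident}
\cL JY=2\omega JZ,\qquad \ps{Z,Z}+2\omega\ps{Z,Y}=M:=2\|\partial_1Q\|_2^2+2\omega^2\|Q\|_2^2 .
\end{equation}
In phase space we set $\bR=(R,-\omega JR)$, $\bZ=\partial_z\bR$ and $\bY=(JY,Z+\omega Y)$. With the same errors,
\begin{equation}\label{jordan}
D\cX(\bR)\bY=\bZ,\quad D\cX(\bR)\bZ=0,\quad\Omega(\bY,\bZ)=M,\quad\Omega(\bY,J\bR)=0 .
\end{equation}

Let $\Gamma=(1-v^2)^{-1/2}$, $\omega_v=\omega/\Gamma$ and $Q_v(x)=e^{-i\omega\Gamma vx_1}Q(\Gamma x_1,x')$. The soliton with velocity $-ve_1$ has Cauchy datum $\mathbf Q_v=(Q_v,\,v\partial_1Q_v-i\omega_vQ_v)$. It has charge $C$ and is a critical point of $\E-\omega_v\Ch+v\int p_1$. The incoming pair is
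\[
\bB_v(z)=\mathbf Q_v(x^+)+\mathbf Q_v(x^-)=\bR_z-v\bY_z+O(v^2).
\]

\subsection{Results}

Theorem \ref{thm-main} follows from the next six results. The first two reduce all slow collisions to a single solution, in which the solitons fall from infinity with zero speed.

\begin{theorem}\label{thm-U}
There are a symmetric solution $U$ of \eqref{ham}, with $\E(U)=2m(C)$ and $\Ch(U)=2C$, and real functions $\zeta,\gamma$ such that, as $t\to-\infty$ and with $a=-\dot\zeta$,
\[
e^{\kappa\zeta}\sim c|t|(\log|t|)^{-\frac{N-1}4},\quad a\sim\frac1{\kappa|t|},\quad\frac{\ddot\zeta}{\dot\zeta}\sim\kappa a,\quad\gamma=O(a^{1/2}).
\]
Moreover $e^{\mu|x|}U(t)\in X$ for $t$ near $-\infty$, $U=e^{\gamma J}\bR_\zeta+O(a)$ in $H^2\times H^1$, and in $X$
\[
\dot U=\dot\zeta\bZ_\zeta+O(a^{4/3}),\qquad \ddot U=\ddot\zeta\bZ_\zeta+\dot\zeta^2\partial_z\bZ_\zeta+O(a^{7/3}).
\]
\end{theorem}

\begin{theorem}\label{thm-slow}
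There are $s_*\in\R$ and $K,v_0>0$ such that every symmetric solution satisfying \eqref{data}, with $0<v<v_0$ and $L\ge1/v$, comes at some positive time within distance $O(\sqrt v)$ of $\{e^{i\vartheta}U(s_*):\vartheta\in\R\}$.
\end{theorem}

The next two results hold for arbitrary solutions. For a unit vector $\theta$ define the mean outward momentum
\[
P_\theta[t_1,t_2]=\frac1{t_2-t_1}\int_{t_1}^{t_2}\!\int_{\theta\cdot x>0}\theta\cdot p\;dx\,dt .
\]
It is almost increasing, although the nonlinearity is attractive.

\begin{lemma}\label{lem-mom}
For every $E>0$ there is $K_E$ such that every solution with energy at most $E$ satisfies
\[
P_\theta[t,t+s]\ge P_\theta[0,s]-K_E\,s^{-1/4}\qquad(t\ge0,\ s\ge1).
\]
\end{lemma}

\begin{theorem}\label{thm-loc}
Let $\psi$ be a solution such that $e^{\mu|x|}\Psi(0)\in X$ and $\int|x|\,e(t,x)\,dx\lesssim1+t^{3/4}$ for $t\ge0$. Then, for all $0<\eta<\mu$ and $\eps>0$,
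\[
\|e^{\eta|x|}\Psi(t)\|_X\lesssim e^{\eps t}\qquad(t\ge0).
\]
\end{theorem}

The central point is that $U$ radiates.

\begin{theorem}\label{thm-rad}
For the solution $U$ there is $\theta$ such that $\sup_{s\ge1}s^{1/4}P_\theta[0,s]=+\infty$.
\end{theorem}

The reason is geometric. Seen from the direction $\theta$, with $\theta_1>0$, the exponential tail of the pair has amplitude $e^{\kappa\theta_1\zeta(t)}\approx|t|^{\theta_1}$. If $0<\theta_1<1$, the time Fourier transform of this amplitude has a branch point. If $U$ did not radiate, that transform would be single valued. On the line only $\theta_1=1$ is available, and there is no obstruction.

Finally, let
\[
C_*=\inf\{q>0:\ m(q)+2m(C-q/2)\le2m(C)\}.
\]

\begin{theorem}\label{thm-trap}
We have $C<C_*\le2C$. For every $C'\in(C,C_*)$ there are $\delta,r_0,c>0$ such that (i) and (ii) of Theorem \ref{thm-main} hold for every even solution with $\|\Psi(0)-U(0)\|_X<\delta$.
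\end{theorem}

Several tools are borrowed. Localized energy-momentum functionals come from \cite{MMT}, and their use for strongly interacting pairs from \cite{Ngu,JKL}. Inelasticity is detected through spatial tails in \cite{MM2}, and radiation through complex continuation in the study of breathers \cite{SK}. The splitting into incoming and outgoing waves is due to Enss \cite{Enss}, and Tao \cite{Tao} combined it with the two Duhamel formulas for nonlinear problems.

\section{Proofs}

We first record the consequences of \eqref{nd} for pairs. Let $A$ be large and $z\ge2A$. If $u$ is symmetric and orthogonal to $Z$ and $JR$, then
\begin{equation}\label{coer}
\ps{\cL u,u}+4\omega^2\frac{\ps{R,u}^2}{\ps{R,R}}-\mu^2\int_{|x^+|,|x^-|\ge A}|u|^2\gtrsim\|u\|^2_{H^1},
\end{equation}
uniformly in $A$ and $z$. To see this, use a quadratic partition of unity at scale $A$ around the two solitons. Apply \eqref{nd} to the two inner pieces, which by symmetry satisfy its orthogonality conditions up to $o(1)\|u\|_2$. On the outer piece use $\mu<\kappa$.

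Next, we have
\begin{align*}
D^2H(\bR)(w,w)&=\|w_2+\omega Jw_1\|_2^2+\ps{\cL w_1,w_1},\\
D\Ch(\bR)w&=2\omega\ps{R,w_1}-\ps{w_2+\omega Jw_1,JR}.
\end{align*}
So \eqref{coer} and the Cauchy-Schwarz inequality give, for symmetric $w\in X$ and large $z$,
\begin{equation}\label{coerX}
D^2H(\bR)(w,w)\ge c\|w\|_X^2-c^{-1}\big(|D\Ch(\bR)w|^2+\ps{w_1,JR}^2+\ps{w_1,Z}^2\big).
\end{equation}
Subtracting a multiple of $\bZ$ from $w$ and using \eqref{jordan}, we may replace $\ps{w_1,Z}$ by $\Omega(\bY,w)$ in \eqref{coerX}.

\subsection{Proof of Theorem \ref{thm-U}}\label{s-U}

We construct $\Phi$ for complex $t$ in a half-plane $\mathbb H=\{\re t<-T\}$. On vertical lines \eqref{rot} is elliptic. Fields now take values in $\C^2$, are symmetric, and all products, including $\ps{\cdot,\cdot}$ and the argument of $g$, are extended bilinearly.

\step{Step I. Complex positions.} Write the radial equation for $Q$ as a Volterra equation on horizontal half-lines. This shows that $Q$ extends holomorphically, with the asymptotics \eqref{tail}, to any horizontal strip for $\re r$ large.

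Fix a smooth odd nondecreasing function $\chi$ with $\chi(s)=1$ for $s\ge1/2$. For $z$ in $\Sigma=\{\re z>A^2,\ |\im z|<4/\kappa\}$ and $y\in\R^N$ put
\begin{equation}\label{stretch}
x_1=y_1+(z-A)\chi(y_1),\qquad x'=y',\qquad j=1+(z-A)\chi'(y_1).
\end{equation}
For real $z$ this is a change of variables. For complex $z$ we regard all fields as functions of $y$, and define $\partial_{x_1}=j^{-1}\partial_{y_1}$ and $dx=j\,dy$. If $z=z(t)$, the time derivative at fixed $x$ is $D=\partial_t-\dot z\chi\partial_{x_1}$.

The point $x^\pm$ is real for $\pm y_1\ge1/2$. Elsewhere its real part has length at least $A-1$ and its imaginary part is bounded. So $R,Z,Y$ are holomorphic in $z\in\Sigma$, and they obey the same pointwise bounds as at $\re z$. In particular \eqref{ident} still holds, and $S'(R)=f(Q_+)+f(Q_-)-f(R)$ is an interaction term. Interaction terms are bounded by $|z|^ce^{-2\kappa\re z}$ also in Sobolev norms with weight $e^{\mu|y|}$.

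The equation for $Q$ gives
\[
I(z):=2S(Q)-S(R)=\ps{f(Q_+),Q_-}+O\Big(\int|Q_+Q_-|^2|dx|\Big).
\]
By \eqref{tail}, $z^{(N-1)/2}e^{2\kappa z}I(z)$ is bounded in $\Sigma$ and has a positive limit as $z\to+\infty$. By Montel's theorem the limit is uniform on smaller strips. Let $v_*(z)=-\sqrt{2I(z)/M}$, and let $t(z)$ be a primitive of $1/v_*$ which is real on the real axis. Then $\log(-t(z))$ has derivative $\kappa+o(1)$, so it is injective for $\re z$ large. The inverse $z_0(t)$ is holomorphic for $|\arg(-t)|<3\pi/4$ and $|t|$ large, and
\begin{equation}\label{z0}
\dot z_0=v_*(z_0)\sim\frac1{\kappa t},\qquad e^{\kappa z_0}\sim c\,(-t)(\log|t|)^{-\frac{N-1}4}.
\end{equation}

\step{Step II. The linear problem.} Let $\rho(y)$ be smooth and radial, with $|\nabla\rho|\le1$, $\rho=0$ for $|y|\le2A$, and $\rho-|y|$ constant for large $|y|$. Let $|u|_{k,t}$ be the norm of $e^{\mu\rho}u$ in $H^k((t+i[-1,1])\times\R^N_y)$. For scalar functions of $t$ use the norm of $H^k(t+i[-1,1])$. We write $u=\tO_k(|t|^{-b})$ if $|u|_{k,t}\lesssim|t|^{-b}(\log|t|)^c$ on $\mathbb H$, with constants independent of $T$.

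In this step $z=z_0(t)$. Let $\Pi$ be the projection along $Z,JR$ onto $\{u:\ps{u,Z}=\ps{u,JR}=0\}$. Consider the following system for a field $u$ and two scalars $\beta,\nu$:
\begin{equation}\label{lin}
\begin{gathered}
\Pi u=u,\qquad\Pi\big[(\partial_t^2-2\omega J\partial_t+\cL)u-2\omega\beta JZ+2\omega\nu R-h\big]=0,\\
\beta\ps{Z,Z}+2\omega\ps{JZ,u}=h_1,\qquad\nu\ps{R,R}-2\omega\ps{R,u}=h_2 .
\end{gathered}
\end{equation}
We claim that, for $A$ and then $T$ large, holomorphic data $h=\tO_1(|t|^{-2})$ and $h_1,h_2=\tO_2(|t|^{-2})$ have a holomorphic solution, linear in the data, with $u=\tO_3(|t|^{-2})$ and $\beta,\nu=\tO_2(|t|^{-2})$.

Eliminating $\beta$ and $\nu$, we are led to $\mathcal Au=\Pi\tilde h$ with $\tilde h=\tO_1(|t|^{-2})$, where
\begin{gather*}
\mathcal A=\Pi(\partial_t^2-2\omega J\partial_t+\cL+\mathcal K)\Pi+(1-\Pi)(\partial_t^2+1)(1-\Pi),\\
\mathcal Ku=4\omega^2\frac{\ps{R,u}}{\ps{R,R}}R+4\omega^2\frac{\ps{JZ,u}}{\ps{Z,Z}}JZ .
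\end{gather*}
On a line $t=t_0+i\sigma$ use the norm
\[
\|u\|_*^2=\iint\big(|\partial_\sigma u|^2+|\nabla_xu|^2+|u|^2\big)\,|j|\,dy\,d\sigma .
\]
We show that
\begin{equation}\label{LM}
\re\int\ps{e^{\mu\rho}\mathcal Ae^{-\mu\rho}u,\bar u}\,d\sigma\gtrsim\|u\|_*^2 .
\end{equation}
We have $j/\re j=1+O(1/A)$. The functions $R,Z$ differ from their values at $\re z$, and from $e^{\pm\mu\rho}R$, $e^{\pm\mu\rho}Z$, only far from the solitons. These differences are $O(e^{-cA})$ in $L^\infty$ and in the $H^1$ norm defined by $\nabla_x$ and $|j|\,dy$. Finally $\partial_\sigma j/j$ and $\partial_\sigma\Pi$ are $O(1/T)$.

Thus, with an error $o(1)\|u\|_*^2$, we may replace $z$ by $\re z$ and commute $\Pi$ with $\partial_\sigma$ and with the weight. Now $\partial_t^2=-\partial_\sigma^2$ contributes $\|\partial_\sigma u\|^2$. The operator $-2\omega J\partial_t=2i\omega J\partial_\sigma$ is skew-adjoint. The weight contributes $-\mu^2|\nabla_x\rho|^2$, which is at least $-\mu^2$ and is supported where $|x^\pm|\ge A$. So \eqref{LM} follows from \eqref{coer}.

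By the Lax-Milgram theorem, $\mathcal Au=\Pi\tilde h$ has a unique solution on each line. Since $\mathcal A(1-\Pi)u=0$, it satisfies $\Pi u=u$. Inequality \eqref{LM} survives a further conjugation by $e^{-\delta|\sigma-\sigma_0|}$ with $\delta$ small, which gives $u=\tO_1(|t|^{-2})$.

Next, $(\partial_t^2-2\omega J\partial_t+\cL+\mathcal K)u-\tilde h$ is a combination of $Z$ and $JR$. After differentiating the constraint $\Pi u=u$ twice, its coefficients are given by pairings of $u$, $\partial_tu$ and $\tilde h$ with smooth decaying functions. Interior elliptic regularity in $(\sigma,y)$ then gives $u=\tO_3(|t|^{-2})$. Here the ellipticity constants and the coefficients are controlled by powers of $|z|\approx\log|t|$.

Finally, the operator and the data on the line through $t_0$ depend holomorphically on $t_0\in\mathbb H$, and hence so does the solution. By uniqueness it depends only on $t_0+i\sigma$. The claim is proved.

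\step{Step III. The nonlinear problem.} Let $(u,\beta,\nu)$ lie in the unit ball of the space of holomorphic triples with norm
\[
\sup_{\mathbb H}|t|^{3/2}\big(|u|_{3,t}+|\beta|_{2,t}+|\nu|_{2,t}\big).
\]
Define
\begin{equation}\label{ansatz}
\begin{gathered}
z(t)=z_0\Big(t+\int_{-2T}^t\frac{\beta}{\dot z_0}\Big),\qquad\gamma(t)=\int_{-\infty}^t\nu,\\
\Phi=e^{\gamma J}\big(R_z+v_*(z)JY_z+u\big).
\end{gathered}
\end{equation}
Then $z-z_0$ and $\gamma$ are $O(|t|^{-1/2})$, and $\dot z=v_*(z)+\beta+\tO_2(|t|^{-2})$. We impose
\begin{equation}\label{system}
\Pi u=u,\qquad\Pi e^{-\gamma J}\cF(\Phi)=0,\qquad H=2S(Q),\qquad\Ch=2C,
\end{equation}
where $\Pi$ is still taken at $z_0$, and $\partial_t$ is replaced by $D$ in $\cF,H,\Ch$.

In expanding these equations, $v_*$ has order $|t|^{-1}$. The quantities $u,\beta,\nu,\ddot z,\dot\nu$ have order $|t|^{-3/2}$, and interaction terms have order $|t|^{-2}$ up to logarithms. In terms of order $|t|^{-3/2}$ we may replace $z$ by $z_0$. By \eqref{ident}, the two terms $-2\omega v_*JZ$ and $v_*\cL JY$ of order $|t|^{-1}$ cancel. Since $H^3$ is an algebra in dimension $N+1\le4$, we obtain
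\begin{multline*}
e^{-\gamma J}\cF(\Phi)=\ddot zZ+\dot\nu JR+(\partial_t^2-2\omega J\partial_t+\cL)u\\
-2\omega\beta JZ+2\omega\nu R+\tO_1(|t|^{-2}).
\end{multline*}
If $\Pi u=u$, then $\ps{\partial_tu,Z}$ and $\ps{\partial_tu,JR}$ are $\tO_2(|t|^{-2})$. Using \eqref{ident} again,
\begin{align*}
\Ch-2C&=2\omega\ps{R,u}-\nu\ps{R,R}+\tO_2(|t|^{-2}),\\
H-2S(Q)&=\tfrac12Mv_*(z)^2-I(z)\\
&\quad+v_*(z)\big(\beta\ps{Z,Z}+2\omega\ps{JZ,u}\big)+\tO_2(|t|^{-3}).
\end{align*}
The terms $\frac12Mv_*^2$ and $I$ cancel. So, on the subspace $\Pi u=u$, system \eqref{system} takes the form \eqref{lin}, with data which depend holomorphically on $(u,\beta,\nu)$ and satisfy the bounds of Step II.

Solving \eqref{lin} maps the unit ball holomorphically into a ball of radius $o(1)$ as $T\to\infty$. By the Cauchy estimates this map is a contraction on the ball of radius $1/2$. Its fixed point is real for real $t$, by uniqueness. We call $\zeta$ the corresponding function $z$.

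\step{Step IV. Real times.} For real $t$ we have $e^{-\gamma J}\cF(\Phi)=\lambda_1Z+\lambda_2JR$. Since $H$ and $\Ch$ are constant,
\[
\ps{\cF(\Phi),D\Phi}=\ps{\cF(\Phi),J\Phi}=0 .
\]
Also $D\Phi/\dot\zeta=Z+o(1)$ and $J\Phi=JR+o(1)$ in $L^2$. Hence $\lambda_1=\lambda_2=0$, and $\Phi$ solves \eqref{rot}. Let $U$ be the corresponding global solution of \eqref{ham}. By the Cauchy estimates on discs of radius $|t|/4$, each time derivative of $u,\beta,\nu$ gains a factor $|t|^{-1}$ on the real axis. The stated asymptotics now follow from \eqref{z0} and \eqref{ansatz}. \qed

\subsection{Proof of Theorem \ref{thm-slow}}

Here $\|\cdot\|$ is the norm of $X$. For a weight $\varphi(x_1)$ put $P_\varphi(w)=-\ps{w_2,\varphi\,\partial_1w_1}$. Let $\eps>0$ be a small constant, to be fixed in Step III, and let $z_1=(1+\eps)\kappa^{-1}\log(1/v)$.

\step{Step I. Free flight.} By the implicit function theorem, write $\Psi=e^{\vartheta J}(\bB_v(z)+w)$ with $w_1\perp Z,JR$. Differentiating these conditions gives $|\dot z+v|\lesssim\|w\|$. We work as long as $z\ge z_1$ and $\|w\|\le cv$, with $c$ so small that $-2v\le\dot z\le-v/2$.

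Let $\varphi=\chi(2x_1/(\eps z))$ and $\kappa'=(1-\eps/3)\kappa$. Let $\mathcal G$ be $\E-\omega_v\Ch+vP_\varphi$, evaluated at $\Psi$, minus twice the critical value at $\mathbf Q_v$. On the set where $\varphi\ne\pm1$, the pair $\bB_v(z)$ has norm $O(e^{-\kappa'z})$. Taylor expansion, conservation of charge and \eqref{coerX} give
\[
c\|w\|^2\le\mathcal G+O(e^{-2\kappa'z}+L^{-2K}),\qquad|\mathcal G(0)|\lesssim L^{-2K}.
\]
The local conservation law for the momentum gives
\[
|\dot{\mathcal G}|\lesssim\frac vz\big(\|w\|^2+e^{-2\kappa'z}\big).
\]
Gronwall's lemma in the variable $z$ yields
\[
\|w\|^2\lesssim L^{-2K}(L/z)^{K_1}+e^{-2\kappa'z},
\]
where $K_1$ does not depend on $K,v,L$. Take $K=K_1+2$. Since $L\ge1/v$ and $(1+\eps)(1-\eps/3)>1$, we get $\|w\|=o(v)$ as $v\to0$. So $z$ reaches $z_1$ at some time $t_1$. At that time, up to a phase,
\begin{equation}\label{t1}
\Psi(t_1)=\bR_{z_1}-v\bY_{z_1}+o(v).
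\end{equation}

\step{Step II. Comparison with $U$.} For $t\ge t_1$ we use a new decomposition,
\[
e^{i\omega t}\Psi=e^{\vartheta J}(U(s)+w),\qquad\Omega(\bY_z,w)=\ps{w_1,JR_z}=0,\qquad z=\zeta(s).
\]
By \eqref{jordan} it exists while $w$ is small and $s\le s_*$, if $s_*$ is close enough to $-\infty$. Dots denote derivatives of $U$ and $\zeta$, evaluated at $s$, and primes denote $d/dt$. Put $a=-\dot\zeta$, $b=(s'-1)\dot\zeta$ and $\mathcal Z=\dot U/\dot\zeta=\bZ+O(a^{1/3})$. Then $z'=-a+b$ and
\begin{equation}\label{weq}
w'=D\cX(U)w+(0,r)-b\mathcal Z-\vartheta'J(U+w),
\end{equation}
where $r=f(U_1+w_1)-f(U_1)-f'(U_1)w_1$ is $O(\|w\|^2)$ in $H^{-1}$.

Now let $\varphi=\chi(x_1/z)$, and define the excess of outward momentum over that of $U$ by
\[
\Xi=\Omega(w,\mathcal Z)+P_\varphi(w).
\]
Differentiating the orthogonality conditions and using \eqref{jordan}, we find
\begin{equation}\label{mod}
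|b|+|\vartheta'|\lesssim\|w\|,\qquad b=\Xi/M+O\big((a^{1/3}+\|w\|)\|w\|\big).
\end{equation}
We claim that
\begin{equation}\label{Xi}
\Xi'=-(\ddot\zeta/\dot\zeta)\,\Xi+O(\|w\|^2/z).
\end{equation}
Indeed $\ddot U=D\cX(U)\dot U$ and $\Omega(JU,\dot U)=0$. So \eqref{weq} gives exactly
\[
\Omega(w,\mathcal Z)'=-\frac{\ddot\zeta}{\dot\zeta}\,\Omega(w,\mathcal Z)+b\,\Omega\Big(w,\frac{\ddot U-\ddot\zeta\mathcal Z}{\dot\zeta^2}\Big)+\ps{r,\mathcal Z_1}+\vartheta'\Omega(w,J\mathcal Z).
\]
By Theorem \ref{thm-U}, the last three terms equal
\begin{equation}\label{three}
b\,\Omega(w,\partial_z\bZ)+\ps{r,Z}+\vartheta'\Omega(w,J\bZ)+O(a^{1/3}\|w\|^2).
\end{equation}

In $P_\varphi(w)'$, the free Klein-Gordon part and the time dependence of $\varphi$ contribute $O(\|w\|^2/z)$. Multiples of $Jw$ contribute nothing. For the remaining modulation terms, note that
\[
DP_\varphi(w)\eta=\Omega(w,-\varphi\partial_1\eta)+O(\|w\|\|\eta\|/z),
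\]
and that $-\varphi\partial_1$ acts on $\bR$ and $\bZ$ as $\partial_z$, up to $O(a^{1/3})$. So these terms contribute $-b\,\Omega(w,\partial_z\bZ)-\vartheta'\Omega(w,J\bZ)+O(\|w\|^2/z)$. With $G=F(U_1+w_1)-F(U_1)-f(U_1)\cdot w_1$, the terms containing $f$ contribute
\begin{align*}
-\ps{f(U_1+w_1)-f(U_1),\varphi\partial_1w_1}&=\int G\,\partial_1\varphi+\ps{r,\varphi\partial_1U_1}\\
&=-\ps{r,Z}+O(\|w\|^2/z).
\end{align*}
These contributions cancel \eqref{three}, which proves \eqref{Xi}. The computation is justified by mollification, because $f(\psi)\in L^1_{loc}L^2$.

At time $t_1$ we have $a=o(v)$. Hence \eqref{t1} gives $w=-v\bY+o(v)$ and $\Xi=-Mv+o(v)$. It follows that the conserved quantities satisfy $H(\Psi)-H(U)=O(v^2)$ and $\Ch(\Psi)-\Ch(U)=O(v)$. Since $DH(U)w=-a\,\Omega(w,\mathcal Z)$, inequality \eqref{coerX} gives
\begin{equation}\label{wbound}
\|w\|^2\lesssim v^2+a|\Xi| .
\end{equation}
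Also $|\Xi|\lesssim\|w\|$. If $|\Xi|$ exceeds a large multiple of $v$, these two bounds imply $\|w\|^2\lesssim a|\Xi|$. Then $|\Xi|$ decreases by \eqref{Xi}, because $\ddot\zeta/\dot\zeta\sim\kappa a$ and $z$ is large. Therefore
\begin{equation}\label{wfinal}
|\Xi|\lesssim v,\qquad\|w\|^2\lesssim v^2+av
\end{equation}
as long as $s\le s_*$, and the decomposition persists until $s=s_*$. For small $v$ the constants do not depend on $\eps$.

\step{Step III. The solitons do not turn back.} It remains to show that $s$ reaches $s_*$. Let $q=Ma-\Xi$, so that $q(t_1)=Mv+o(v)$. From $a'=-(\ddot\zeta/\dot\zeta)z'$ and \eqref{mod}, \eqref{Xi}, \eqref{wfinal} we get
\[
z'=-q/M+O\big((v+a)^{4/3}\big),\qquad q'=Ma\,\ddot\zeta/\dot\zeta+O\big((v^2+a^2)/z\big).
\]
As long as $q/(2M)\le-z'\le2q/M$ and $q>0$, this implies
\[
-\frac{d(q^2)}{dz}\ge c\,a^2-c^{-1}\,\frac{v^2}z\,\mathbf 1_{\{a\le v\}} .
\]
We have $d\log a/dz\sim-\kappa$. So the integral of $dz/z$ over $\{z\le z_1,\ a\le v\}$ is at most $\eps+o(1)$. Fixing $\eps$ small and integrating, we obtain $q\ge c_1(v+a)$, with $c_1$ independent of $s_*$ and $v$. For $s_*$ near $-\infty$ and $v$ small, this strictly improves the assumed bounds on $z'$. Hence $z'\le-c_1v/(2M)$ until $s=s_*$, and \eqref{wfinal} completes the proof. \qed

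\subsection{Proof of Lemma \ref{lem-mom}}

We may take $\theta=e_1$ and, by continuous dependence, compactly supported data. Let
\[
\Theta(t,y)=\int(x_1-y)_+\,e(t,x)\,dx,\qquad y\in\R .
\]
This function is convex in $y$ and $E$-Lipschitz in each variable, and $\partial_t\Theta=\int_{x_1>y}p_1$. We show by a maximum principle that it is almost convex in $t$. More precisely, on an interval $[t_1,t_2]$ of length $\ell^4\ge1$,
\begin{equation}\label{convex}
\Theta(t,0)\le\frac{t_2-t}{t_2-t_1}\Theta(t_1,0)+\frac{t-t_1}{t_2-t_1}\Theta(t_2,0)+O(\ell^3).
\end{equation}

Let $k\ge0$ be smooth, even, supported in $[-1,1]$ and of integral one, and let $k_\ell=\ell^{-1}k(\cdot/\ell)$. Put
\[
\Theta_\ell=k_\ell*_y\Theta-\tfrac14\int k_\ell(x_1-y)|\psi|^2dx=\Theta+O(\ell).
\]
The flux of $p_1$ in the direction $x_1$ is $|\partial_1\psi|^2+\frac12|\psi_t|^2-\frac12|\nabla\psi|^2-W$. Together with the equation for $\partial_t^2|\psi|^2$, this gives
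\[
\partial_t^2\Theta_\ell=\int k_\ell(x_1-y)\Big(|\partial_1\psi|^2+\tfrac12W'(\psi)\cdot\psi-W(\psi)\Big)-\tfrac14\int k_\ell''(x_1-y)|\psi|^2 .
\]
Let $E_\ell(t,y)$ be the energy in the slab $|x_1-y|<\ell$. Since $|\frac12W'\cdot\psi-W|\lesssim|\psi|^4+|\psi|^6$, the Sobolev inequality in the slab gives
\begin{equation}\label{lower}
\partial_t^2\Theta_\ell\gtrsim-\ell^{-3}E_\ell-\ell^{-1}E_\ell^2 .
\end{equation}

Let $B(t,y)$ be affine in $t$ and equal to $k_{\ell^3}*\Theta(t_i,\cdot)+\ell^{-3}y^2$ at $t=t_i$, $i=1,2$. Then $\partial_y^2B\lesssim\ell^{-3}$, and $B\ge\Theta$ at $t_1$ and $t_2$ by convexity. For $K_2>0$, the function
\[
\Theta_\ell-B-K_2\ell^{-5}(t-t_1)(t_2-t)
\]
attains its maximum on $[t_1,t_2]\times\R$. At a maximum point its second difference in $y$ with step $3\ell$ is nonpositive. The second difference of $k_\ell*\Theta$ is at least $\ell E_\ell$, and those of the other terms are $O(1/\ell)$. So $E_\ell\lesssim\ell^{-2}$ at that point, and \eqref{lower} gives $\partial_t^2\Theta_\ell\gtrsim-\ell^{-5}$.

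For $K_2$ large the maximum is therefore attained at $t_1$ or $t_2$, where the function is at most $O(\ell)$. Evaluating at $y=0$ gives \eqref{convex}.

By \eqref{convex}, the average $P_\theta$ over an interval of length $\ell^4$ is, up to $O(1/\ell)$, at least its average over any initial subinterval of at least half the length. With the same error it is at most its average over any such final subinterval. Summing over dyadic lengths,
\[
P_\theta[0,s]-O(s^{-1/4})\le P_\theta[0,t+s]\le P_\theta[t,t+s]+O(s^{-1/4}).
\]
This proves the lemma. \qed

\subsection{Proof of Theorem \ref{thm-loc}}

We start with a linear estimate. Write $\ps\xi=\sqrt{1+\xi\cdot\xi}$, and let $\ps D$ be the corresponding Fourier multiplier.

\begin{lemma}\label{lem-wedge}
Let $w_{tt}-\Delta w+w=G$, with $\|(w,w_t)(t)\|_X+\|G\|_{L^1([t,t+1],L^2)}\lesssim1$ for $t\ge0$. Put $n(t,\rho)=\|(w,w_t)(t)\|_{X(x_1>\rho)}$. For $0\le t\le T$, $|\lambda|\le2$, $0<h\le1$ and $d\ge1$, let
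\[
\Gamma(s)=\rho+\lambda(s-t)-d-h|s-t| .
\]
Then
\[
n(t,\rho)\lesssim n(0,\Gamma(0))+n(T,\Gamma(T))+\int_0^T\|G(s)\|_{L^2(x_1>\Gamma(s))}ds+(1+T)e^{-chd}.
\]
\end{lemma}

\begin{proof}
The function $u=w_t-i\ps Dw$ solves $u_t+i\ps Du=G$. The operators $\ps D^{\pm1}$ are bounded between $H^1$ and $L^2$ with weight $e^{x_1/2}$. So, after replacing $d$ by $d/3$, it suffices to prove the estimate with $\|u(t)\|_{L^2(x_1>\rho)}$ in place of $n$, and to apply it to $w$ and $\bar w$.

Let $\varpi(\xi)=\xi_1/\ps\xi-\lambda$ and
\[
\pi_\pm(\xi)=\frac1{\sqrt\pi}\int_{-\infty}^{\pm\sqrt{d/h}\,\varpi(\xi)}e^{-r^2}dr,\qquad\pi_++\pi_-=1 .
\]
Express $\pi_-(D)u(t)$ by Duhamel's formula from time $0$, and $\pi_+(D)u(t)$ by Duhamel's formula from time $T$. It is then enough to show that
\[
\big\|\mathbf 1_{x_1>\rho}\,\pi_\pm(D)e^{i(s-t)\ps D}\,\mathbf 1_{x_1<\Gamma(s)}\big\|_{L^2\to L^2}\le e^{-chd}\qquad\text{for }\tau:=\pm(s-t)\ge0 .
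\]
We treat the plus sign; the other case is symmetric. Conjugating by $e^{\eta x_1}$, with $0<\eta\le1/2$, replaces $\xi$ by $\xi+i\eta e_1$. With $\varpi_-=\max(-\varpi(\xi),0)$ we have
\begin{gather*}
\im\ps{\xi+i\eta e_1}=\eta\xi_1/\ps\xi+O(\eta^2),\\
\log|\pi_+(\xi+i\eta e_1)|\le\frac dh\Big(O(\eta^2)-\frac12\varpi_-^2\Big).
\end{gather*}
So the logarithm of the operator norm is at most
\[
-\eta(d+h\tau)+O\Big(\eta^2\Big(\tau+\frac dh\Big)\Big)+\sup_{\varpi_-\ge0}\Big(\tau\eta\varpi_--\frac d{2h}\varpi_-^2\Big).
\]
For $\eta=c_1hd/(d+h\tau)$ this is at most $(-c_1+O(c_1^2))hd$. Take $c_1$ small.
\end{proof}

We prove the theorem in the direction $e_1$; other directions are identical. Let now $n(t,\rho)=\|\Psi(t)\|_{X(x_1>\rho)}$. In this subsection $v$ denotes an arbitrary small positive number, and constants may depend on it. By hypothesis $n(t,vt)\lesssim t^{-1/8}$, and $n(t,vt+\rho_0)$ is small for all $t\ge0$ if $\rho_0$ is large.

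Let $w$ be $\psi$ multiplied by a smooth function of $x_1-vt-\rho_0$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. By \eqref{small}, $w$ satisfies the assumptions of Lemma \ref{lem-wedge}. For $x_1>vt+\rho_0+2$ we have $w=\psi$ and $G=f(\psi)$.

\step{Step I. Polynomial decay.} Suppose that $n(t,vt)\lesssim t^{-\sigma}$ for every $v$. Applying \eqref{small} on intervals of the form $[s,(1+v)s]$ gives
\[
\int_t^\infty\|f(\psi(s))\|_{L^2(x_1>2vs)}\,ds\lesssim t^{-3\sigma}.
\]
Use Lemma \ref{lem-wedge} with $\rho=8vt$, $\lambda=4v$, $h=v$, $d=vt$ and $T=t^3$. Then $\Gamma(s)\ge2vt+3vs$. The initial term is exponentially small. So is the contribution of $s\le vt$, by \eqref{small} at time $0$. We obtain $n(t,8vt)\lesssim t^{-3\sigma}$. After four iterations, $n(t,vt)\lesssim(1+t)^{-4}$ for every $v$.

\step{Step II. Exponential decay.} For large $\ell$ let
\[
\Gamma_\ell(t)=2vt+\sqrt{\ell(t+\ell)},\qquad n_*(\ell)=\sup_{t\ge0}n(t,\Gamma_\ell(t)).
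\]
The function $n_*$ decreases to zero. Let $T=e^{c_2\ell}$ with $c_2$ small. For $t\ge T$, Step I bounds $n(t,2vt)$ by a multiple of $T^{-4}$. For $t\le T$ use Lemma \ref{lem-wedge} with
\[
\rho=\Gamma_\ell(t),\quad\lambda=\Gamma_\ell'(t),\quad d=\tfrac1{40}\sqrt{\ell(t+\ell)},\quad h=\tfrac1{40}\sqrt{\ell/(t+\ell)} .
\]
Then $hd=\ell/1600$. Moreover $d+h|s-t|$ is at most one tenth of the value at $s$ of the tangent to $\sqrt{\ell(\cdot+\ell)}$ at $t$. By concavity,
\[
\Gamma(s)\ge2vs+\tfrac9{10}\sqrt{\ell(s+\ell)}\ge\Gamma_{\ell/2}(s)+1 .
\]
By \eqref{small} on unit time intervals and Step I, the source term is bounded by
\[
\sum_{k\ge0}n(k,\Gamma_{\ell/2}(k))^3\lesssim n_*(\ell/2)^{5/2}\sum_{k\ge0}(1+k)^{-2}.
\]
Thus $n_*(2\ell)\le\frac12e^{-c\ell}+\frac12n_*(\ell)^2$ for large $\ell$. Induction gives $n_*(\ell)\lesssim e^{-c'\ell}$.

Consider the property
\begin{equation}\label{P}
n(t,vt+r)\lesssim e^{-\eta r}\qquad(t,r\ge0).
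\end{equation}
Since $\Gamma_\ell(t)\le3vt+O(\ell)$ and $v$ is arbitrary, we have shown that for each $v$ it holds with some $\eta>0$.

\step{Step III. The rate of decay.} Assume \eqref{P} for $(\eta,v)$, with $\eta<\mu$. We prove it for $(\eta',v')$ whenever $\eta'<\bar\eta:=\min(3\eta,\mu)$ and $v'>v$. By \eqref{small}, summed over unit slabs,
\begin{equation}\label{Gbound}
\|e^{\eta'x_1}G\|_{L^1([t,t+1],L^2)}\lesssim e^{v\eta't}\qquad(0<\eta'<\bar\eta).
\end{equation}
Let $u=w_t-i\ps Dw$. By \eqref{Gbound} and Plancherel's theorem in $x'$, for almost every $\xi'\in\R^{N-1}$ the function
\[
\alpha(\xi_1)=\hat u(0,\xi)+\int_0^\infty e^{is\ps\xi}\hat G(s,\xi)\,ds=\lim_{t\to\infty}e^{it\ps\xi}\hat u(t,\xi)
\]
is holomorphic in
\[
\{\xi_1:\ 0<\im\xi_1<\bar\eta,\ \im\ps\xi>v\im\xi_1\}.
\]
This set is the part of the half-strip $\re\xi_1>0$, $0<\im\xi_1<\bar\eta$ which lies outside the ellipse $(v^{-2}-1)(\re\xi_1)^2+(1-v^2)(\im\xi_1)^2=\ps{\xi'}^2$. So it is connected. By \eqref{P}, $\alpha$ vanishes where $\im\xi_1<\eta$. Hence $\alpha\equiv0$.

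We now estimate $\hat u(t)$ in $L^2$ on $\{\im\xi_1=\eta'\}$. Where $\im\ps\xi\ge v'\eta'$ we use
\[
\hat u(t)=-\int_t^\infty e^{i(s-t)\ps\xi}\hat G(s)\,ds .
\]
Elsewhere we use Duhamel's formula from time $0$. In both regions \eqref{Gbound} gives the bound $O(e^{v'\eta't})$. The same holds for $\bar w$, and \eqref{P} follows for $(\eta',v')$.

After finitely many iterations, \eqref{P} holds for any given $\eta<\mu$ and $v>0$. Using finitely many directions, we obtain the theorem. \qed

\subsection{Proof of Theorem \ref{thm-rad}}\label{s-rad}

Suppose the theorem is false, and let $\psi=e^{-i\omega t}U_1$. Fix a real $t_0<-2T$. The weighted norm $\|e^{\mu|x|}U(t)\|_X$ is finite at $t_0$, and hence at all times by the local energy inequality. Since
\[
\frac d{dt}\int(\theta\cdot x)_+e=\int_{\theta\cdot x>0}\theta\cdot p,
\]
we have $\int|x|e\lesssim1+t^{3/4}$ for $t\ge0$. So Theorem \ref{thm-loc} applies.

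Because $N\ge2$, there is a unit vector $\theta$ with $\theta_1=1/2$. For $\tau\in\C$ let $k=\sqrt{1-\tau^2}$. The function $\cosh(k\,\theta\cdot x)$ is entire in $\tau$. Define
\begin{align*}
\phi(t,\tau)&=e^{i\omega t}\int\cosh(k\,\theta\cdot x)\,\psi\,dx&&(|\re k|<\mu),\\
n(t,\tau)&=e^{i\omega t}\int\cosh(k\,\theta\cdot x)\,f(\psi)\,dx&&(|\re k|<3\mu).
\end{align*}
By Theorem \ref{thm-loc} and the Sobolev inequality, $\phi$, $\phi_t$ and $n$ are $O(e^{\eps t})$ as $t\to+\infty$, for every $\eps>0$.

In the coordinates \eqref{stretch}, these integrals extend holomorphically to $t\in\mathbb H$. For this, replace $e^{i\omega t}\psi$ by $\Phi_1+i\Phi_2$, where $\Phi_1,\Phi_2$ are the components of \eqref{ansatz}, and treat $f$ in the same way. The extensions grow polynomially, locally uniformly in $\tau$. For $|\re k|<\mu$, equation \eqref{eq} gives
\begin{equation}\label{exact}
\partial_t\Big[e^{i(\tau-\omega)t}\big(\phi_t-i(\omega+\tau)\phi\big)\Big]=e^{i(\tau-\omega)t}n
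\end{equation}
for real $t$, and hence also in $\mathbb H$.

\step{Step I. Absence of monodromy.} For $|\re k|<3\mu$ consider the holomorphic functions
\begin{align*}
\cT_0(\tau)&=\int_{t_0}^{+\infty}e^{i(\tau-\omega)t}n\,dt&&(\im\tau>0),\\
\cT_\pm(\tau)&=\int_{t_0}^{t_0\pm i\infty}e^{i(\tau-\omega)t}n\,dt&&(\pm(\re\tau-\omega)>0).
\end{align*}
For real $\tau$ we have $|\re k|\le1<3\mu$. So $\cT_0$ is holomorphic in a thin rectangle $\mathcal O=\{|\re\tau|<2,\ 0<\im\tau<\eps_0\}$.

Near $\tau=\pm3/2$ we have $|\re k|<\mu$. There \eqref{exact} shows that $\cT_0=\cT_\pm$, since both equal minus the bracket at $t_0$. By analytic continuation, $\cT_\pm=\cT_0$ in $\mathcal O\cap\{\pm(\re\tau-\omega)>0\}$. Thus $\cT_+$ and $\cT_-$ have the same boundary values on $\mathcal O\cap\{\re\tau=\omega\}$.

Let $0\le h\in C_c^\infty(0,\infty)$, $h\not\equiv0$, and let $s>0$ be small. Integrate this equality at $\tau=\omega+is\lambda$ against $h(\lambda)$, and put $t=t_0+i\sigma/s$. We obtain
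\begin{equation}\label{zero}
\int_\R d\sigma\int_0^\infty h(\lambda)\,e^{-s\lambda t_0}e^{-i\lambda\sigma}\,n(t_0+i\sigma/s,\ \omega+is\lambda)\,d\lambda=0 .
\end{equation}
The passage to boundary values is justified because the inner integral decays rapidly in $\sigma$, by integration by parts in $\lambda$.

\step{Step II. The branch point.} Let $b(k)=\int f(Q)e^{k\theta\cdot x}dx$, so that $b(\kappa)=b_0>0$. For real $z$, and hence for $z\in\Sigma$,
\[
\int\cosh(k\,\theta\cdot x)\big(f(Q_+)+f(Q_-)\big)dx=2b(k)\cosh(kz/2).
\]
By \eqref{ansatz} and $3\mu>1$, the function $f(\Phi)-f(Q_+)-f(Q_-)$ is $O(|t|^{-c})$ in $L^1(e^{|y|}dy)$ for some $c>0$. For $k$ near $\kappa$ we have $|\cosh(k\,\theta\cdot x)|\lesssim e^{|y|}|e^{k\zeta/2}|$. Therefore
\[
n(t,\tau)=e^{k\zeta(t)/2}\big(b(k)+o(1)\big)\qquad(|t|\to\infty,\ t\in\mathbb H),
\]
uniformly for $\tau$ in a complex neighbourhood of $\omega$.

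At $\tau=\omega+is\lambda$ we have $k=\kappa+O(s)$. So \eqref{z0} gives, for $\sigma\ne0$,
\[
e^{-\kappa z_0(-1/s)/2}\,n(t_0+i\sigma/s,\ \omega+is\lambda)\longrightarrow b_0(-i\sigma)^{1/2}\qquad(s\to0).
\]
The left side is $O(1+|\sigma|)$, uniformly for small $s$ and for $\lambda$ in compact subsets of $\C$. By the Cauchy estimates, so are its derivatives in $\lambda$. We may thus pass to the limit in \eqref{zero}, and we find
\[
\int_\R(-i\sigma)^{1/2}\,\hat h(\sigma)\,d\sigma=0,\qquad\hat h(\sigma)=\int h(\lambda)e^{-i\lambda\sigma}d\lambda .
\]
But $(-i\sigma)^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{i\sigma\lambda})\lambda^{-3/2}d\lambda$. Hence this integral equals $-\sqrt\pi\int h(\lambda)\lambda^{-3/2}d\lambda<0$, a contradiction. \qed

\subsection{Conclusion of the proofs}

\noindent\textbf{Proof of Theorem \ref{thm-trap}.}

\step{Step I. The ratio energy/charge.} The function $m$ is even. Multiplying $\psi_t$ by a constant shows that it is continuous and strictly increasing on $(0,\infty)$, and $m(q)\to m(0)=0$ as $q\to0$. The dilation $\Psi(x/\lambda)$, $\lambda>1$, has charge $\lambda^N\Ch(\Psi)$ and energy
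\[
\lambda^N\E(\Psi)-\tfrac12(\lambda^N-\lambda^{N-2})\|\nabla\psi\|_2^2 .
\]
So $m(q)/q$ is nonincreasing, and $C_*\le2C$.

If $m(q)/q=m(C)/C$ for some $q\in(0,C)$, then $\|\nabla\psi_n\|_2\to0$ along minimizing sequences for $m(q)$. This gives $\int F(\psi_n)\to0$ and $m(q)\ge q$, contrary to $m(C)<C$. Hence $m(q)>q\,m(C)/C$ on $(0,C)$. It follows that
\begin{equation}\label{gap}
m(q)+2m(C-q/2)>2m(C)
\end{equation}
for $0<q\le C$. By continuity $C_*>C$. Inequality \eqref{gap} also holds for $q<0$.

\step{Step II. A dichotomy.} Let $\Psi_n$ be even, with $\E(\Psi_n)\to2m(C)$ and $\Ch(\Psi_n)\to2C$. We claim that along a subsequence one of the following holds:
\begin{itemize}
\item[(a)] some fixed ball centred at $0$ contains charge greater than $C'$ and energy greater than $m(C')$;
\item[(b)] the energy in every fixed ball tends to $0$, and $\|p(\Psi_n)\|_{L^1}\to0$.
\end{itemize}
We may assume that the energy densities converge vaguely to a measure of mass $E_0$. Choose $r_n\to\infty$ so slowly that the energies in the balls of radii $r_n\pm2$ both tend to $E_0$. We may assume that the charge in $\{|x|<r_n\}$ tends to some $q$. By averaging over directions, there are unit vectors $\theta_n$ such that the energy in $\{|x|>r_n-2,\ |\theta_n\cdot x|<2\}$ tends to $0$.

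Cut $\Psi_n$ smoothly along the sphere $|x|=r_n$ and, outside it, along $\theta_n\cdot x=0$. This changes the energy and the charge by $o(1)$. By evenness, the two outer pieces each have charge $C-q/2+o(1)$. Hence
\[
E_0\ge m(q),\qquad 2m(C)-E_0\ge2m(C-q/2).
\]
By Step I, either $q\ge C_*$ or $q=0$. In the first case (a) holds, because the charge density is $O(e)$. In the second case $E_0=0$, and each outer piece has charge tending to $C$ and energy tending to $m(C)$. So the last two terms of \eqref{polar} tend to zero for each piece. Since
\[
|p|\le|\psi_t+i\tilde\omega\psi|\,|\nabla\psi|+|\tilde\omega\psi|\,\big(|\nabla\psi|^2-|\nabla|\psi||^2\big)^{1/2},
\]
we get (b).

\step{Step III. Trapping.} Let $E=2m(C)+1$. By Theorem \ref{thm-rad} there are $\theta$ and $s\ge1$ such that $P_\theta[0,s]>K_Es^{-1/4}$ for $U$. This is an open condition on the datum. By Lemma \ref{lem-mom} there is $c_0>0$ such that all solutions starting near $U(0)$ satisfy
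\begin{equation}\label{escape}
P_\theta[t,t+s]\ge c_0\qquad\text{for all }t\ge0 .
\end{equation}

We claim that, for $\delta$ small and $r_0$ large, at every $t\ge0$ some centred ball of radius at most $r_0$ has charge at least $C'$ and energy at least $m(C')$. Otherwise there are even solutions with $\Psi_n(0)\to U(0)$, and times $t_n\ge0$, at which this fails with $r_0=n$. Then a subsequence of $\Psi_n(t_n)$ satisfies (b).

By the local energy inequality, for each fixed $t\in[0,s]$ the energy of $\Psi_n(t_n+t)$ in every ball also tends to zero. So no subsequence of it satisfies (a), and $\|p(\Psi_n(t_n+t))\|_{L^1}\to0$. By dominated convergence this contradicts \eqref{escape}. The claim gives (i), because $\E(\Psi)-m(C')<m(C)$ for small $\delta$.

For (ii), integrate the energy conservation law on $[0,t]$ against the weight $\min((\theta\cdot x)_+,2t)$. For $0<c<1$ this gives
\[
P_\theta[0,t]\le cE+2\int_{|x|>ct}e(t)+\int_{|x|>t}e(0).
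\]
By \eqref{escape} the left side is at least $c_0-o(1)$. So (ii) holds for $c$ small. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm-main}.} Fix $C'\in(C,C_*)$, and take $\delta$ from Theorem \ref{thm-trap}. By Theorem \ref{thm-slow} and continuous dependence, if $v_0$ is small then at some time the solution is within $\delta/2$ of $U(0)$, up to a phase. Solutions with nearby even data are within $\delta$ at the same time. Theorem \ref{thm-trap} applies to all of them. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor-sextic}.} By \cite[Proposition 2.1]{BBBM}, the infimum of $\int(|\nabla u|^2+2W(u))/\int u^2$ is $\alpha_0$. Hence $\inf_qm(q)/q=\sqrt{\alpha_0}$, and $m(C)/C\to\sqrt{\alpha_0}<\sqrt8/3$ as $C\to\infty$.

For existence we follow \cite{BBBM}. By \eqref{polar} and rearrangement, $m(C)$ is the infimum over radial $u\ge0$ of
\[
\mathcal J(u)+\frac\varrho2+\frac{C^2}{2\varrho},\qquad\mathcal J(u)=\int\tfrac12|\nabla u|^2-F(u),\quad\varrho=\|u\|_2^2 .
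\]
Along a minimizing subsequence, $\varrho_n\to\varrho>0$, and $u_n\to u$ weakly in $H^1$ and strongly in $L^4$. So $\mathcal J(u)\le\lim\mathcal J(u_n)\le m(C)-C<0$. Dilating $u$ to mass $\varrho$ does not increase $\mathcal J$, and gives a minimizer. By the Pohozaev identities, the frequency of any ground state satisfies $\sqrt{\alpha_0}<\omega<m(C)/C$.

We use the following results of Lewin and Rota Nodari \cite[Section 3, Theorems 2 and 4]{LR}. For $0<\kappa^2<1-\alpha_0$ the positive radial solution $Q$ is unique. The kernel of $-\Delta+\kappa^2-f'(Q)$ is spanned by $JQ$ and the $\partial_jQ$. The mass $\mathcal M(\kappa^2)=\|Q\|_2^2$ is smooth, and $\mathcal M'/\mathcal M\to+\infty$ as $\kappa^2\to1-\alpha_0$. Hence, for large $C$,
\[
\frac d{d\omega}(\omega\mathcal M)=\mathcal M-2\omega^2\mathcal M'<0 .
\]

The form in \eqref{nd} is nonnegative at a minimizer, and it is a compact perturbation of a coercive form. Since $(-\Delta+\kappa^2-f'(Q))\partial_\omega Q=2\omega Q$, any null vector equals $\lambda\,\partial_\omega Q$ modulo $JQ$ and the $\partial_jQ$. Substituting it in the null vector equation gives $\lambda\,\frac d{d\omega}(\omega\mathcal M)=0$. So $\lambda=0$, and the ground state is nondegenerate. \qed

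\end{document}
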